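# The volume growth of the Kobayashi metric on convex domains and Teichmüller spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the volume entropy of the Kobayashi metric on an arbitrary bounded convex domain in $\mathbb C^n$: it always equals that of the unit ball. More precisely, the Bergman volume of every Kobayashi ball of radius $R$ lies between $\sinh^{2n}R$ and $240^n\sinh^{2n}R$, and the lower bound is sharp. The same method shows that balls in Teichmüller space have purely exponential growth, uniformly in their centre.

**Contents.** 1. Introduction. 2. Notation, conventions, and basic facts. 3. Sublevel sets of the Green function. 4. A Schwarz lemma for the Bergman kernel. 5. Counting jets. 6. Proofs of the main results.

## 1. Introduction

A bounded convex domain in $\mathbb R^n$ carries the Hilbert metric, and a bounded convex domain in $\mathbb C^n$ carries the Kobayashi metric. On the unit ball, both are hyperbolic. A conjecture going back to Colbois and Verovic [CV04] states that the volume entropy of a Hilbert metric never exceeds that of the ball. It was proved in the plane in [BBV10], and in general by Tholozan [Tho17] and by Vernicos and Walsh [VW21]. This entropy depends on the boundary, and it vanishes for polytopes.

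We consider the same problem for the Kobayashi metric. For smooth strongly convex domains and for symmetric domains, the answer can be read off from boundary asymptotics or explicit formulas. For general convex domains, the invariant metrics are known up to multiplicative constants (see [NP03]), which does not determine an exponential growth rate. To our knowledge this rate has not been computed, although we are not aware that the question has been recorded as a formal conjecture.

Let $K$ be the Bergman kernel on the diagonal, $\lambda$ the Lebesgue measure, and $I_x$ the unit ball of the infinitesimal Kobayashi metric at $x$. Błocki and Zwonek treated the infinitesimal version of the problem.

**Theorem 1.1** ([BZ15]). *Let $\Omega\subset\mathbb C^n$ be a bounded convex domain. Then $1\le K(x)\,\lambda(I_x)\le 4^n$ for every $x\in\Omega$.*

The *Bergman volume* $\mu=K\lambda$ is invariant under biholomorphisms. Write $B(x,R)$ for the open Kobayashi ball. In the unit ball of $\mathbb C^n$ one has $\mu(B(x,R))=\sinh^{2n}R$. Our main result compares every convex domain with this model, at every centre and every scale.

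**Theorem 1.2.** *Let $\Omega\subset\mathbb C^n$ be a bounded convex domain. For all $x\in\Omega$ and $R>0$,*
$$\sinh^{2n}R\ \le\ \mu\big(B(x,R)\big)\ \le\ 240^n\sinh^{2n}R .$$
*The first inequality is an equality if $\Omega$ is balanced with centre $x$.*

**Corollary 1.3.** *In the setting of Theorem 1.2, let $\mathcal H$ be the $2n$-dimensional Hausdorff measure of the Kobayashi distance. Then*
$$4^{-n}\ \le\ \frac{\mathcal H\big(B(x,R)\big)}{\frac{\pi^n}{n!}\sinh^{2n}R}\ \le\ 240^n .$$
*In particular, $\lim_{R\to\infty}\frac1R\log\mathcal H(B(x,R))=2n$.*

Thus the complex analogue of the entropy conjecture holds. In contrast with the real case, every convex domain is extremal. The number $240$ is not optimal, and we do not determine the best constant.

The method also applies to Teichmüller space. Athreya, Bufetov, Eskin and Mirzakhani [ABEM12] used the Teichmüller flow to find the asymptotic volume of balls with a fixed centre. The estimates known to us that hold for all centres, including those deep in the thin part, allow a subexponential loss (see the count of net points in [EM11]). We remove this loss.

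**Theorem 1.4.** *Let $\mathcal T$ be the Teichmüller space of a surface of finite type, of complex dimension $n\ge1$, with the Teichmüller distance. There is a constant $C$, depending only on $n$, such that for all $x\in\mathcal T$ and $R>0$,*
$$\sinh^{2n}R\ \le\ \mu\big(B(x,R)\big)\ \le\ C\sinh^{2n}R .$$
*Moreover, if $\mathcal N\subset\mathcal T$ is a maximal $1$-separated set and $R\ge2$, then*
$$C^{-1}e^{2nR}\ \le\ \#\big(\mathcal N\cap B(x,R)\big)\ \le\ Ce^{2nR}.$$

The proofs use neither boundary estimates nor dynamics. We filter the Bergman space by the order of vanishing at the centre of the ball. For the upper bounds, a Schwarz lemma shows that functions vanishing to order a large multiple of $e^{2R}$ contribute little to the Bergman kernel on $B(x,R)$. The volume is then bounded by a number of jets. The comparison of a Schwarz lemma with a count of jets goes back to Siegel [Sie55], and it underlies Bost's algebraicity criteria [Bos01].

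The lower bounds come from the following inequality, which does not require convexity.

**Theorem 1.5.** *Let $\Omega\subset\mathbb C^n$ be a bounded pseudoconvex domain, and let $g$ be its pluricomplex Green function with pole at $x$. For $0<r<1$,*
$$\mu\big(\{g<\log r\}\big)\ \ge\ \Big(\frac{r^2}{1-r^2}\Big)^n .$$
*Equality holds if $\Omega$ is balanced with centre $x$.*

Section 2 collects the results that we quote. Section 3 proves Theorem 1.5. Section 4 establishes the Schwarz lemma, and Section 5 converts it into a volume bound. In Section 6 we prove Theorem 1.2, Corollary 1.3 and Theorem 1.4.

## 2. Notation, conventions, and basic facts

**2.1. Conventions.** Throughout, $\Omega$ is a bounded domain in $\mathbb C^n$ with a base point $x$. We write $\Delta$ for the unit disc and $\mathbb B$ for the Euclidean unit ball. The Kobayashi distance $k$ is normalized by $k_\Delta(0,r)=\operatorname{artanh}r$.

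**2.2. The vanishing filtration.** Let $A^2$ be the Hilbert space of square-integrable holomorphic functions on $\Omega$. Let $A^2_j$ be the closed subspace of functions vanishing to order at least $j$ at $x$. Set
$$K_j(z)=\sup\{|f(z)|^2: f\in A^2_j,\ \|f\|\le1\},\qquad K=K_0 .$$
Polynomials belong to $A^2$. Hence $A^2_j$ has codimension $\binom{n+j-1}{n}$, and $H_j:=A^2_j\ominus A^2_{j+1}$ has dimension $\binom{n+j-1}{j}$. Since $\bigcap_jA^2_j=0$, the space $A^2$ is the Hilbert sum of the $H_j$.

The function $K-K_j$ is the sum of $|e|^2$ over an orthonormal basis of $(A^2_j)^\perp$. Therefore
$$\int_\Omega (K-K_j)\,d\lambda=\binom{n+j-1}{n}.\tag{2.1}$$

**2.3. The Lempert and Green functions.** Let $\ell(z)$ be the infimum of the numbers $s\in(0,1)$ for which there is a holomorphic map $\psi\colon\Delta\to\Omega$ with $\psi(0)=x$ and $\psi(s)=z$.

The Green function $g$ is the largest negative plurisubharmonic function on $\Omega$ with $g(z)\le\log|z-x|+O(1)$ near $x$. If $x+\varepsilon\mathbb B\subset\Omega$, then $g(z)\le\log(|z-x|/\varepsilon)$ on that ball. If $\Omega$ is pseudoconvex and balanced with centre $x=0$, then $\{g<\log r\}=r\Omega$. We refer to [JP13] for these facts.

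If $\Omega$ is convex, Lempert's theorem ([Lem81], see also [JP13]) gives
$$\ell(z)=e^{g(z)}=\tanh k(x,z).\tag{2.2}$$

**2.4. Teichmüller space.** Let $0<\sigma\le 1$. We call $\Omega$ *$\sigma$-squeezed* if every $z\in\Omega$ is sent to $0$ by some biholomorphism of $\Omega$ onto a domain $D_z$ with $\sigma\mathbb B\subset D_z\subset\mathbb B$.

The Bers embedding realizes $\mathcal T$ as a bounded pseudoconvex domain, which is $\sigma$-squeezed for some $\sigma=\sigma(n)$ (see [Nag88], [Yeu09]). By Royden's theorem [Roy71], the Teichmüller distance is the Kobayashi distance. Since any two points lie on a Teichmüller disc, it follows that $\ell=\tanh k(x,\cdot)$. Krushkal [Kru92] proved that $e^g=\tanh k(x,\cdot)$ (see also [Miy19]). Thus (2.2) holds for $\mathcal T$ as well.

**2.5. Berndtsson's convexity theorem.** We use the following consequence of [Ber09, Theorem 1.1]. See [BL16, Section 2] for non-smooth weights.

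**Theorem 2.6.** *Suppose that $\Omega$ is pseudoconvex. Let $(\varphi_t)_{t\in\mathbb R}$ be bounded functions on $\Omega$, depending continuously on $t$ in the uniform norm, such that $(\tau,z)\mapsto\varphi_{\operatorname{Re}\tau}(z)$ is plurisubharmonic on $\mathbb C\times\Omega$. Let $\xi\neq0$ be a functional of the form $\xi(f)=\sum_{|\alpha|\le j}c_\alpha\partial^\alpha f(x)$. Let $\|\xi\|_t$ be its norm with respect to $\|f\|_t^2=\int_\Omega|f|^2e^{-\varphi_t}d\lambda$. Then $t\mapsto\log\|\xi\|_t$ is convex.*

## 3. Sublevel sets of the Green function

In this section we prove Theorem 1.5. The next lemma is a form of the monotonicity of higher order Bergman kernels in [BZ20]. We include a proof, following the method of [BL16].

**Lemma 3.1.** *Suppose that $\Omega$ is pseudoconvex, and let $e\in H_j$ have norm one. Then*
$$\int_{\{g<\log r\}}|e|^2\,d\lambda\ \ge\ r^{2(n+j)}\qquad(0<r<1).$$

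*Proof.* The functional $\xi=\langle\,\cdot\,,e\rangle$ vanishes on $A^2_{j+1}$, so it is a linear combination of derivatives of order at most $j$ at $x$. Fix $p>0$, and apply Theorem 2.6 to
$$\varphi_t=p\max(g-t,0).$$
The function
$$h(t)=\log\|\xi\|_t^2+2(n+j)t$$
is convex. Since $\varphi_0=0$, we have $h(0)=0$.

Choose $\varepsilon>0$ with $x+\varepsilon\mathbb B\subset\Omega$. For $t\le0$, the weight $\varphi_t$ vanishes on the Euclidean ball with centre $x$ and radius $\varepsilon\exp(t)$. Cauchy's estimates on this ball give
$$|\xi(f)|^2\le c\,\exp\big(-2(n+j)t\big)\,\|f\|_t^2,$$
with $c$ independent of $t$ and $f$. So $h$ is bounded above on $(-\infty,0]$. Being convex, it is non-decreasing, and hence $h(t)\le0$ for $t\le0$.

Since $\xi(e)=1$, we obtain
$$\int_\Omega|e|^2\exp(-\varphi_t)\,d\lambda\ \ge\ \|\xi\|_t^{-2}\ \ge\ \exp\big(2(n+j)t\big).$$
As $p\to\infty$, the left side tends to $\int_{\{g\le t\}}|e|^2d\lambda$. The lemma follows by letting $t$ increase to $\log r$. ∎

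*Proof of Theorem 1.5.* Sum the inequality of Lemma 3.1 over orthonormal bases of all the spaces $H_j$. This gives
$$\mu\big(\{g<\log r\}\big)\ \ge\ \sum_{j\ge0}\binom{n+j-1}{j}r^{2(n+j)}=\frac{r^{2n}}{(1-r^2)^n}.$$
If $\Omega$ is balanced with centre $0$, then $\{g<\log r\}=r\Omega$, and $H_j$ is the space of homogeneous polynomials of degree $j$. Equality then holds in Lemma 3.1 by a change of variables. ∎

**Example 3.2.** Without (2.2), the sublevel sets in Theorem 1.5 cannot be replaced by Kobayashi balls. The punctured disc has the same Bergman kernel as the disc. For fixed $R$, its ball $B(x,R)$ shrinks to the puncture as $x\to0$, so $\mu(B(x,R))\to0$.

## 4. A Schwarz lemma for the Bergman kernel

**Definition 4.1.** Let $A\ge1$. We say that $(\Omega,x)$ has *property $S(A)$* if
$$K_j(z)\le A\,\ell(z)^j\,K(z)\qquad\text{for all } j\ge1 \text{ and } z\in\Omega .$$

The constant $A$ is not allowed to grow as $z$ approaches the boundary. This is what will give purely exponential volume bounds.

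We first treat convex domains, starting from a standard consequence of Harnack's inequality.

**Lemma 4.2.** *Suppose that $\Omega$ is convex, and let $\phi\colon\Delta\to\Omega$ be holomorphic. Then*
$$K(\phi(\eta))\le\Big(\frac{1+|\eta|}{1-|\eta|}\Big)^{2n}K(\phi(0))\qquad(\eta\in\Delta).$$

*Proof.* Put $\theta=(1-|\eta|)/(1+|\eta|)$ and $T(w)=\phi(\eta)+\theta\,(w-\phi(0))$. Let $u$ be a real affine function that is positive on $\Omega$. Harnack's inequality for $u\circ\phi$ gives $u(\phi(\eta))\ge\theta\,u(\phi(0))$. Hence
$$u(T(w))\ge\theta\,u(w)>0\qquad(w\in\Omega).$$
The domain $\Omega$ is the intersection of the open half-spaces containing it, so $T(\Omega)\subset\Omega$. Monotonicity and the transformation rule for Bergman kernels now give
$$K(\phi(\eta))\le K_{T(\Omega)}(\phi(\eta))=\theta^{-2n}K(\phi(0)).\qquad∎$$

**Proposition 4.3.** *If $\Omega$ is convex, then $(\Omega,x)$ has property $S(64^n)$ for every $x$.*

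*Proof.* Let $f\in A^2_j$ with $\|f\|\le1$. Let $\psi\colon\Delta\to\Omega$ be holomorphic with $\psi(0)=x$ and $\psi(s)=z$, where $0<s<1$.

For $\eta=(\zeta-s)/(1-s\zeta)$ we have
$$\frac{1+|\eta|}{1-|\eta|}\le\frac4{1-|\eta|^2}=\frac{4|1-s\zeta|^2}{(1-s^2)(1-|\zeta|^2)}.$$
Apply Lemma 4.2 to $\psi$, viewed as a function of $\eta$. We get
$$|f(\psi(\zeta))|^2\le K(\psi(\zeta))\le K(z)\left(\frac{4|1-s\zeta|^2}{(1-s^2)(1-|\zeta|^2)}\right)^{2n}.$$

Since $f\circ\psi$ vanishes to order at least $j$ at $0$, the function
$$F(\zeta)=\frac{f(\psi(\zeta))}{\zeta^j(1-s\zeta)^{2n}}$$
is holomorphic on $\Delta$. On the circle $|\zeta|=\sqrt s$ it satisfies
$$|F|^2\le s^{-j}K(z)\left(\frac4{(1-s^2)(1-s)}\right)^{2n}.$$
By the maximum principle, the same bound holds at $\zeta=s$, where
$$|F(s)|^2=s^{-2j}(1-s^2)^{-4n}|f(z)|^2 .$$
Therefore
$$|f(z)|^2\le\big(4(1+s)\big)^{2n}s^jK(z)\le64^ns^jK(z).$$
We conclude by taking the supremum over $f$ and the infimum over $\psi$. ∎

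For squeezed domains, a bound on the Bergman metric replaces Lemma 4.2.

**Proposition 4.4.** *Suppose that $\Omega$ is $\sigma$-squeezed, and set $a=(n+1)\sigma^{-2n-2}$. Then $(\Omega,x)$ has property $S(2^a)$ for every $x$.*

*Proof.* *Step 1.* We recall the usual comparison between the Bergman and Kobayashi metrics (see [Yeu09]). For every holomorphic map $\psi\colon\Delta\to\Omega$,
$$\frac{\partial^2}{\partial\zeta\partial\bar\zeta}\log K(\psi(\zeta))\le\frac a{(1-|\zeta|^2)^2}.\tag{4.1}$$
By biholomorphic invariance, it suffices to check this at $\zeta=0$, assuming that $\psi(0)=0$ and $\sigma\mathbb B\subset\Omega\subset\mathbb B$. The vector $v=\psi'(0)$ has length at most one by the Schwarz lemma. The left side of (4.1) equals
$$K(0)^{-1}\sup\{|df_0(v)|^2: f(0)=0,\ \|f\|\le1\}.$$
Comparison with $\mathbb B$ gives $K(0)\ge n!/\pi^n$. Comparison with $\sigma\mathbb B$ bounds the supremum by $(n+1)\sigma^{-2n-2}n!/\pi^n$. This proves (4.1).

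*Step 2.* Take $f$, $\psi$ and $s$ as in the proof of Proposition 4.3. We may assume that $f(z)\ne0$. By (4.1), the function
$$u(\zeta)=\log\big|\zeta^{-j}f(\psi(\zeta))\big|^2-\log K(\psi(\zeta))-a\log(1-|\zeta|^2)$$
is subharmonic on $\Delta$. Since $|f|^2\le K$, we have
$$u\le-j\log s-a\log(1-s)\qquad\text{on the circle }|\zeta|=\sqrt s.$$
The maximum principle at $\zeta=s$ gives
$$|f(z)|^2\le(1+s)^as^jK(z)\le2^as^jK(z),$$
and the proposition follows. ∎

## 5. Counting jets

**Proposition 5.1.** *Suppose that $(\Omega,x)$ has property $S(A)$. Then, for every $R>0$,*
$$\mu\big(\{\ell<\tanh R\}\big)\ \le\ 2e^n\Big(1+\frac2n\log(2A)\Big)^n\cosh^{2n}R .$$

*Proof.* Put $r=\tanh R$ and
$$m=\left\lfloor\frac{\log(2A)}{\log(1/r)}\right\rfloor .$$
Then $Ar^{m+1}\le\frac12$. By property $S(A)$, on the set $\{\ell<r\}$ we have $K_{m+1}\le\frac12K$, that is, $K\le2(K-K_{m+1})$. Equation (2.1) yields
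$$\mu\big(\{\ell<r\}\big)\le2\binom{n+m}{n}\le2e^n\Big(1+\frac mn\Big)^n.$$
Finally, $2\log(1/r)\ge1-r^2=\cosh^{-2}R$, so that $m\le2\log(2A)\cosh^2R$. The proposition follows because $\cosh R\ge1$. ∎

The following example shows that there is no entropy bound for the Bergman volume of Kobayashi balls in general pseudoconvex domains.

**Example 5.2.** For an integer $N\ge1$, put $\rho(z)=\exp\big(-(1-|z|^2)^{-N}\big)$, and consider the bounded pseudoconvex Reinhardt domain
$$\Omega=\{(z,w)\in\Delta\times\mathbb C:\ |w|^2<\rho(z)\}.$$
Moving first along the disc $\{w=0\}$ and then along a vertical disc, we see that $B(0,R+1)$ contains
$$E=\{|z|<\tanh R,\ 4|w|^2<\rho(z)\}.$$

Set $\delta=\cosh^{-2}R$ and $q_m(t)=(1-t)^m\exp(-t^{-N})$. The monomials $z^m$ are orthogonal, and
$$\frac{\int_E|z^m|^2d\lambda}{\int_\Omega|z^m|^2d\lambda}=\frac14\,\frac{\int_\delta^1q_m\,dt}{\int_0^1q_m\,dt}.$$
Suppose that $\delta\le\frac16$ and $m\le\frac1{12}\delta^{-N-1}$. Then $q_m\le\exp(-\delta^{-N})$ on $(0,\delta)$, whereas on $(2\delta,3\delta)$ we have
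$$q_m\ge\exp\big(-6m\delta-\tfrac12\delta^{-N}\big)\ge\exp(-\delta^{-N}).$$
So the ratio above is at least $\frac18$. Summing over these $m$, we obtain
$$\mu\big(B(0,R+1)\big)\ge\tfrac1{96}\cosh^{2N+2}R$$
for large $R$. The growth rate is thus at least $2N+2$, although $n=2$.

## 6. Proofs of the main results

Throughout this section $r=\tanh R$. By (2.2),
$$B(x,R)=\{\ell<r\}=\{g<\log r\},\qquad \frac{r^2}{1-r^2}=\sinh^2R .$$

*Proof of Theorem 1.2.* The lower bound and the case of equality follow from Theorem 1.5. We prove the upper bound in two steps.

*Step 1. Large balls.* Suppose that $r\ge\frac12$. By Proposition 4.3, we may apply Proposition 5.1 with $A=64^n$. We have
$$e\Big(1+\frac2n\log(2A)\Big)\le e\,(1+2\log128)<30 .$$
Since $\cosh R\le2\sinh R$, it follows that
$$\mu(B(x,R))\le2\cdot30^n\cosh^{2n}R\le240^n\sinh^{2n}R .$$

*Step 2. Small balls.* Suppose that $r\le\frac12$. We argue as for the upper bound in Theorem 1.1. Consider the balanced domain
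$$D=\{v\in\mathbb C^n:\ x+\overline\Delta\,v\subset\Omega\}.$$
The mean value inequality on $x+D$ gives $K(x)\,\lambda(D)\le1$.

Let $z\in B(x,R)$, and write $z=\psi(s)$ with $\psi\colon\Delta\to\Omega$ holomorphic, $\psi(0)=x$ and $0<s<r$. Let $L$ be a complex linear form such that $\operatorname{Re}L(w-x)<1$ for all $w\in\Omega$. The Schwarz lemma for the half-plane gives
$$|L(z-x)|\le\frac{2s}{1-s}<4r .$$
These half-spaces cut out $\Omega$, so $z\in x+4rD$. Moreover, $K(z)\le9^nK(x)$ by Lemma 4.2. Therefore
$$\mu(B(x,R))\le9^n(4r)^{2n}K(x)\,\lambda(D)\le144^n\sinh^{2n}R .\qquad∎$$

*Proof of Corollary 1.3.* On a bounded convex domain, the infinitesimal Kobayashi metric is a continuous family of norms, and $k$ is the associated length distance (see [JP13]). By Busemann's formula [Bus47], the measure $\mathcal H$ has density $\frac{\pi^n}{n!}\lambda(I_z)^{-1}$ with respect to $\lambda$. Theorem 1.1 then gives
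$$4^{-n}\,\frac{\pi^n}{n!}\,\mu\ \le\ \mathcal H\ \le\ \frac{\pi^n}{n!}\,\mu ,$$
and the corollary follows from Theorem 1.2. ∎

*Proof of Theorem 1.4.* We use the facts recalled in 2.4. The lower bound on the volume is again Theorem 1.5.

If $r\ge\sigma/2$, then $\cosh R\le(2/\sigma)\sinh R$, and the upper bound follows from Propositions 4.4 and 5.1.

If $r\le\sigma/2$, identify $\mathcal T$ with $D_x$. The Schwarz lemma gives $B(x,R)\subset r\mathbb B$. Each point of $r\mathbb B$ is the centre of a Euclidean ball of radius $\sigma/2$ contained in $D_x$. Hence $K\le\frac{n!}{\pi^n}(2/\sigma)^{2n}$ on $r\mathbb B$, and
$$\mu(B(x,R))\le(2r/\sigma)^{2n}\le(2/\sigma)^{2n}\sinh^{2n}R .$$
This proves the upper bound on the volume, with a constant $C_0$ depending only on $n$.

Finally, the balls of radius $\frac12$ centred at the points of $\mathcal N$ are disjoint, and those of radius $1$ cover $\mathcal T$. Since the volume bounds hold at every centre, we obtain
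$$\frac{\sinh^{2n}(R-1)}{C_0\sinh^{2n}1}\ \le\ \#\big(\mathcal N\cap B(x,R)\big)\ \le\ \frac{C_0\sinh^{2n}(R+\frac12)}{\sinh^{2n}\frac12}.$$
For $R\ge2$, both bounds are comparable to $e^{2nR}$, with constants depending only on $n$. ∎
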